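# The indecomposable modules of the generalized quaternion groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finite-dimensional indecomposable modules of every generalized quaternion group, including $Q_8$, over an algebraically closed field of characteristic 2. The list is explicit and has no repetitions. The classification extends to a class of weighted surface algebras and their mutations, and so to all blocks with quaternion defect group and one or three simple modules.

## 1. Introduction

**Previous results.** The 2-groups of tame representation type in characteristic 2 are the Klein four, dihedral, semidihedral and generalized quaternion groups (Bondarenko–Drozd [BD]). The indecomposable modules are known for the first three families:

- Klein four: Bašev [Ba];
- dihedral: Bondarenko [Bo] and Ringel [Rn];
- semidihedral: Bondarenko–Drozd [BD] and Crawley-Boevey [C2].

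For quaternion groups, tameness is deduced from an embedding in a semidihedral group, which does not give a list of modules. The stable Auslander–Reiten quiver consists of tubes of rank at most two [E], and special families such as the endotrivial modules are known [D, CT]. The blocks with these defect groups have been determined [E, EEKLS]. To our knowledge, their indecomposable modules have not been classified, even for $kQ_8$.

**New results.** Theorem A classifies the indecomposable modules of all generalized quaternion groups. Theorem B extends it to algebras with several simple modules.

**Method.** Erdmann, Jaworska-Pastuszak and Skowyrski [EJS] classify algebras of period four as follows. They pass to a coarser "shadow", list the shadows, and reconstruct using four-periodic resolutions. Mutation removes the configurations not covered by known classifications.

Our argument for modules has a similar outline, with a different kind of shadow. Section 3 lists the shadows. Section 4 reconstructs a module from its shadow using a four-periodic resolution. Section 5 removes the bad configuration by an exchange in the stable category, and Section 6 shows that the resulting shadow is unique. The idea of encoding a relation $x^2=(yx)^{m-1}y$ by an idempotent comes from the semidihedral case [C2].

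## 2. The classification

Let $k$ be algebraically closed, of any characteristic. Modules are finite-dimensional left modules. Fix $m\ge2$, and put $N=2m$ and
$$p=(xy)^{m-1},\quad c=(yx)^{m-1},\quad q=y(xy)^{m-2},\quad q'=x(yx)^{m-2}.$$
Then
$$p=xq=q'y,\qquad c=qx=yq',\qquad cy=yp,\qquad xc=px.\tag{1}$$
Let
$$\Lambda=k\langle x,y\rangle/(x^2-cy,\ y^2-px,\ x^2y,\ yx^2,\ y^2x,\ xy^2),\tag{2}$$
with radical $J$. This is the local symmetric algebra of quaternion type [E, III.1]. It has a basis consisting of the alternating words of length less than $N$ and the socle element $\zeta=(xy)^m=(yx)^m=x^3=y^3$.

If $\operatorname{char}k=2$ and $Q$ is the generalized quaternion 2-group of order $4m$, then Dade's presentation gives $kQ/\operatorname{soc}\cong\Lambda/\operatorname{soc}$ ([D], [E, Ch. III]). Hence $kQ$ and $\Lambda$ have the same non-projective indecomposable modules.

### Shadows and data

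For a $\Lambda$-module $V$ killed by $x^2$ and $y^2$, put $H_x=\ker x/\operatorname{im}x$ and $H_y=\ker y/\operatorname{im}y$.

A **shadow** is a module $V$ over $k\langle x,y\rangle/(x^2,y^2,c)$ together with idempotent linear maps $\varepsilon$ on $H_x$ and $\varepsilon'$ on $H_y$. Morphisms are module maps whose induced maps commute with the idempotents.

A **datum** is a $\Lambda$-module $V$ killed by $x^2,y^2$, with linear maps $U\xrightarrow{\iota}V\xrightarrow{\pi}U$ and $U'\xrightarrow{\iota'}V\xrightarrow{\pi'}U'$ such that
$$x\iota=0,\quad \pi x=0,\quad \pi c=0,\quad \pi\iota=1,$$
$$y\iota'=0,\quad \pi'y=0,\quad c\iota'=0,\quad \pi'\iota'=1.$$
Put
$$\delta=\pi q\iota,\qquad \delta'=\pi'q'\iota',\qquad \theta=\pi'p\iota.$$
The datum is **reduced** if $cV=0$, and **good** if $\delta'$ is nilpotent.

A reduced datum defines a shadow, with $\varepsilon=\iota\pi$ and $\varepsilon'=\iota'\pi'$. Every shadow arises in this way. It determines the datum up to isomorphism and the changes
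$$\iota\mapsto\iota+x\gamma,\quad \pi\mapsto\pi+\tau x,\quad \iota'\mapsto\iota'+y\gamma',\quad \pi'\mapsto\pi'+\tau'y.\tag{3}$$

### The module of a datum

Put
$$G(V)=V\oplus\bigoplus_{i=0}^{N-1}a_iU\oplus\bigoplus_{i=0}^{N-1}b_iU'.$$
Here $a_i,b_i$ are the inclusions of copies of $U,U'$. The coordinate projections are $\mathrm{pr},a_i^*,b_i^*$. A word that has subscript $V$, or directly follows $\pi$ or $\pi'$, is evaluated in $V$. Define the action as follows.

| on | $x$ | $y$ |
|---|---|---|
| $v\in V$ | $x_Vv+a_{N-1}\pi v+b_{N-2}\pi'pv$ | $y_Vv+b_{N-1}\pi'v$ |
| $a_0$ | $\iota$ | $a_1$ |
| $a_1$ | $a_2$ | $p_V\iota+a_{N-1}\delta$ |
| $a_i,\ 2\le i\le N-3$ | $a_{i+1}$ if $i$ is odd, else $0$ | $a_{i+1}$ if $i$ is even, else $0$ |
| $a_{N-2}$ | $0$ | $a_{N-1}+b_{N-2}\theta$ |
| $b_0$ | $b_1+b_{N-2}\delta'$ | $\iota'$ |
| $b_i,\ 1\le i\le N-2$ | $b_{i+1}$ if $i$ is even, else $0$ | $b_{i+1}$ if $i$ is odd, else $0$ |
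| $a_{N-1},\ b_{N-1}$ | $0$ | $0$ |

For $v\in V$ the table gives
$$pv=p_Vv+a_{N-1}\pi qv,\qquad cv=c_Vv+b_{N-1}\pi'q'v.$$
Using these formulas and evaluating on each summand, we obtain
$$\begin{aligned}x^2=cy&=(a_{N-1}+b_{N-2}\theta)a_0^*+b_{N-1}(\pi'p\,\mathrm{pr}+\delta'b_0^*),\\ y^2=px&=(p_V\iota+a_{N-1}\delta)a_0^*+b_{N-1}(b_0^*+\theta a_1^*).\end{aligned}\tag{4}$$
The four zero relations in (2) follow from (4) and the table. So $G(V)$ is a $\Lambda$-module, and $\zeta$ acts as $b_{N-1}\theta a_0^*$.

We also record
$$\begin{gathered}\mathrm{pr}\,x=x_V\mathrm{pr}+\iota a_0^*,\qquad \mathrm{pr}\,y=y_V\mathrm{pr}+p_V\iota a_1^*+\iota'b_0^*,\\ a_{N-1}^*x=\pi\,\mathrm{pr},\qquad b_{N-1}^*y=\pi'\mathrm{pr},\\ a_{N-1}^*y=a_{N-2}^*+\delta a_1^*,\qquad a_{N-1}^*c=a_1^*.\end{gathered}\tag{5}$$
Moreover $ca_1=a_{N-1}+b_{N-2}\theta$ and $cb_0=b_{N-2}$, while $c$ kills $a_i$ for $i\ge2$ and $b_i$ for $i\ge1$.

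### Bands

Consider the ordered alphabets $x<x^*<x^{-1}$ and $y<y^*<y^{-1}$, where the starred letters are their own inverses. A **band** is a periodic sequence $w=(w_i)_{i\in\mathbb Z}$, with letters alternately from the two alphabets, containing neither $c$ nor $c^{-1}$ as a subword. Bands are taken up to shift and inversion.

A band is **symmetric** if it is a shift of its inverse. In that case it is symmetric about certain starred letters, its *centres*. The **exceptional band** is $\cdots q'y^*q'y^*\cdots$.

A **parameter** for $w$ is a finite-dimensional vector space $P$ with

- an automorphism $T$, if $w$ is not symmetric;
- a pair of idempotents $E_1,E_2$, if $w$ is symmetric.

The indecomposable parameters are classical. In the first case they are the invertible Jordan blocks. In the second they come from the four subspace problem: for each $n\ge1$ there is one of dimension $2n$ for each $\lambda\in k\setminus\{0,1\}$, and there are four further ones of dimension $n$.

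Fix $\varpi\in k\setminus\{0,1\}$. We define a shadow $S(w,P)$ whose underlying space is a sum of copies $v_iP$ of $P$. The letter $w_i$ lies between $v_{i-1}$ and $v_i$.

- If $w$ is not symmetric and has least period $n$, take $0\le i<n$ and put $v_{i+n}=v_iT$.
- If $w$ is symmetric, with consecutive centres $w_0,w_n$, take $0\le i<n$. The idempotent belonging to $w_0$ acts on $v_0P$ as $E_1$. The one belonging to $w_n$ acts on $v_{n-1}P$ as $E_2$.

The other letters act as follows, for $\ell\in\{x,y\}$.

- If $w_i=\ell$, put $\ell v_i=v_{i-1}$. If $w_i=\ell^{-1}$, put $\ell v_{i-1}=v_i$. All remaining actions of $x,y$ are zero.
- If $w_i=\ell^*$, define an operator $e$ on $v_{i-1}P\oplus v_iP\subseteq H_\ell$ satisfying $(e-1)(e-\varpi)=0$. Put $ev_i=v_{i-1}$ if $w_{i+1}w_{i+2}\cdots$ is lexicographically smaller than $w_{i-1}^{-1}w_{i-2}^{-1}\cdots$, and $ev_{i-1}=v_i$ otherwise. The idempotent on this space is $(e-\varpi)/(1-\varpi)$.

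The coordinate inclusions and projections give a reduced datum for $S(w,P)$, its **standard datum**.

**Theorem A.** *Let $w$ be a non-exceptional band and $P$ an indecomposable parameter. Let $V$ be the standard datum of $S(w,P)$, let $U_1$ be a complement of $\ker\theta$ in $U$, and put*
$$M(w,P)=G(V)/\Lambda a_0U_1.$$
*As $w$ and the isomorphism class of $P$ vary, the modules $M(w,P)$ form a complete list, without repetition, of the non-projective indecomposable $\Lambda$-modules. Moreover*
$$\dim M(w,P)=\dim V+2m(\dim U+\dim U')-4m\operatorname{rank}\theta.$$
*In particular, in characteristic 2 and for $m=2^{n-2}$, these modules and the regular module are exactly the indecomposable $kQ_{2^n}$-modules.*

For $Q_8$, the forbidden subword is $yx$ and the exceptional band has period $xy^*$.

As an illustration, take the one-dimensional parameters for the bands with periods $x^*y^*$ and $y^*px^*p^{-1}$. They give dimensions $1,\,2m+1,\,2m+1,\,4m+1$ and $2m-1,\,4m-1,\,4m-1,\,2m-1$. These are the dimensions of the eight indecomposable endotrivial modules.

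## 3. The list of shadows

**Proposition 1.**

1. *Shadows have the Krull–Schmidt property. The $S(w,P)$ with $P$ indecomposable list the indecomposable shadows without repetition.*
2. *If $w$ is non-exceptional, the standard datum of $S(w,P)$ is good. A shadow has a good reduced datum if and only if it has no summand belonging to the exceptional band.*

We call the shadows in (2) **admissible**.

*Proof.* (1) Take the quiver with vertices $o,k_x,k_y,h_x,h_y$ and, for $\ell=x,y$, arrows
$$d_\ell:o\to k_\ell,\qquad i_\ell:k_\ell\to o,\qquad n_\ell:k_\ell\to h_\ell,$$
and a special loop $e_\ell$ at $h_\ell$. Impose the relations
$$d_\ell i_\ell=0,\quad n_\ell d_\ell=0,\quad (i_yd_yi_xd_x)^{m-1}=0,\quad (e_\ell-1)(e_\ell-\varpi)=0.$$
This defines a clannish algebra $\Gamma$. Place $V,\ker\ell,H_\ell$ at $o,k_\ell,h_\ell$. This identifies shadows with the $\Gamma$-modules $Y$ for which both complexes
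$$0\to Y_{k_\ell}\xrightarrow{i_\ell}Y_o\xrightarrow{d_\ell}Y_{k_\ell}\xrightarrow{n_\ell}Y_{h_\ell}\to0$$
are exact. The condition passes to sums and summands.

We use the classification for clannish algebras ([C1], in the explicit form of [BC, Main Theorem]). It says that, when the quadratics have distinct nonzero roots, the string and band modules with indecomposable parameters list the indecomposables without repetition. In these modules an ordinary arrow maps the space at a position isomorphically onto the neighbouring one when the word prescribes it, and to zero otherwise.

Thus a string module fails exactness at an end position, while band modules are exact. Cutting a band of $\Gamma$ at its visits to $o$ gives the blocks
$$i_\ell d_\ell,\qquad i_\ell n_\ell^{-1}e_\ell^*n_\ell i_\ell^{-1},\qquad d_\ell^{-1}i_\ell^{-1},$$
with $\ell$ alternating between $x$ and $y$. These are our letters $\ell<\ell^*<\ell^{-1}$, in the order used in [BC]. The band modules are therefore the $S(w,P)$.

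(2) Consider the standard datum. The operator $q'$ connects two positions in $H_y$ only along a subword $y^*q'y^*$ or its inverse, and it kills the position at which it arrives. A nonzero power of $\delta'$ must therefore cross the next $y^*$ at each step and continue along $q'$ in the same direction. By periodicity, $\delta'$ is nilpotent unless $w$ is exceptional.

Now consider the condition
$$\operatorname{im}(\pi'p)+\operatorname{im}(\delta'-\lambda)=U'\quad\text{for all }\lambda\ne0.\tag{6}$$
Since $yq'=c$ and $yp$ vanish on $V$, the changes (3) fix $\pi'p$ and alter $\delta'$ only by $\pi'p\gamma'$. So (6) depends only on the shadow. It passes to summands, and it holds for good data.

For the exceptional band, $p_V=0$ and $H_y=v_0P\oplus v_{N-3}P$. On $H_y$, the operator $q'$ has kernel and image $v_0P$. Also $e(v_0P)=v_{N-3}P$, so both eigenspaces of $e$ meet $v_0P$ trivially. Hence $U'\neq0$ and $\delta'$ is invertible, and (6) fails. ∎

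## 4. Reconstruction

Write $p=\bar p_ip_i$, where $p_i$ has length $i$. The module $R=\Lambda/\Lambda x$ is uniserial, with basis $r_i=p_ir_0$ for $0\le i\le N-2$. It is killed by $c,x^2,y^2$. The relations give two descriptions of homomorphisms.

- A map $\mu:U\to M$ with $x\mu=0$ defines a homomorphism $R\otimes U\to M$. It is injective exactly when $p\mu$ is.
- A map $\lambda:M\to U$ with $\lambda y=0$ defines a homomorphism $M\to R\otimes U$, namely $z\mapsto\sum_i r_i\otimes\lambda\bar p_iz$. It is surjective exactly when $\lambda p$ is.

The anti-automorphism of $\Lambda$ exchanging $x$ and $y$ gives a duality $D$ on modules, with $DR\cong R$. It also dualizes data, exchanging $\iota$ with $\pi'$, $\pi$ with $\iota'$, and $\delta$ with $\delta'$.

The module $R$ has the four-periodic resolution
$$\cdots\xrightarrow{\cdot x}\Lambda\xrightarrow{\cdot xy}\Lambda\xrightarrow{\cdot y}\Lambda\xrightarrow{\cdot yx}\Lambda\xrightarrow{\cdot x}\Lambda\to R\to0.$$
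This resolution and its dual describe extensions.

**(E1)** Suppose $M/M_1=R\otimes U$, and let $\alpha:U\to M$ lift $u\mapsto r_0\otimes u$. Then $x\alpha:U\to M_1$ is killed by $yx$. Its class modulo $x\operatorname{Hom}_k(U,M_1)$ determines the extension.

**(E2)** Suppose $M_0=R\otimes U'\subseteq M_1$ has quotient $X$, and let $\beta^*:M_1\to U'$ extend the coefficient of $r_{N-2}$. Then $\beta^*y$ factors through $X$. Its class modulo $\operatorname{Hom}_k(X,U')y$ determines the extension.

The module $G(V)$ has submodules
$$G_0=\bigoplus_{i\ge1}b_iU'\ \subseteq\ G_1=V\oplus a_{N-1}U\oplus b_0U'\oplus G_0.$$
Here $G_0=R\otimes U'$ via $r_i=b_{i+1}$, and $G(V)/G_1=R\otimes U$ via $r_i=a_i$. The middle quotient is
$$X(V)=V\oplus sU\oplus tU',$$
$$xv=x_Vv+s\pi v,\quad yv=y_Vv,\quad yt=\iota',\quad xt=xs=ys=0.$$

**Lemma 2.** *Let $V$ be a datum with $\delta$ or $\delta'$ nilpotent. Suppose $M_0\subseteq M_1\subseteq M$ has successive quotients $R\otimes U'$, $X(V)$, $R\otimes U$. Suppose the classes in (E1) and (E2) induce on $X(V)$ the classes of $\iota$ and $\pi'\mathrm{pr}$. Then $M\cong G(V)$.*

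*Proof.* By (E2) we may identify $M_1$ with $G_1$. Choose $\alpha$ with $x\alpha=\iota+h$, where $h:U\to G_0$. Since $yx\iota=0$, also $yxh=0$.

Write $\equiv$ for congruence modulo $x\operatorname{Hom}_k(U,G_1)$. The kernel of $yx$ on $G_0$ is spanned by $b_{N-2}$ and the $b_i$ with $i$ odd. For $u:U\to U'$, we have $b_iu\equiv0$ for odd $i\ge3$, and $b_1u\equiv-b_{N-2}\delta'u$. Hence $h\equiv b_{N-2}u_0$ for some $u_0$.

For any $u:U\to U'$, the map $ua_{N-1}^*$ kills $yG_1$. It therefore defines a homomorphism $\Psi:G_1\to G_0$ vanishing on $G_0$, and
$$\Psi\iota=\sum_i b_{i+1}ua_{N-1}^*\bar p_i\iota\equiv b_1u\delta+b_{N-2}u\equiv b_{N-2}(u-\delta'u\delta).$$
The terms with odd $i<N-3$ vanish because $\bar p_i$ ends in $yx$.

By nilpotence we can solve $u-\delta'u\delta=u_0$. The automorphism $1+\Psi$ of $G_1$ then carries the class of $\iota$ to that of $x\alpha$. Now apply (E1). ∎

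The hypothesis of Lemma 2 is self-dual. Consequently $DG(V)\cong G(DV)$ whenever $\delta$ or $\delta'$ is nilpotent.

**Proposition 3.** *For a good reduced datum, the isomorphism class of $G(V)$ depends only on the shadow.*

*Proof.* Among the changes (3), only the change of $\iota'$ affects $\delta'$. So two good reduced data for one shadow are joined by four single changes through good data. By duality, it suffices to treat changes of $\iota$ and of $\iota'$ between reduced data for which $\delta$ or $\delta'$ is nilpotent.

Changing $\iota$ to $\iota+x_V\gamma$, we may assume $\pi\gamma=0$, by replacing $\gamma$ with $\gamma-\iota\pi\gamma$. Then neither $X(V)$ nor the class of $\iota$ changes, and Lemma 2 applies.

Changing $\iota'$ to $\iota'+y_V\gamma$, we may likewise assume $\pi'\gamma=0$. In $G(V)$ put
$$\beta=b_0+\gamma,\qquad \mu=b_1+x_V\gamma+a_{N-1}\pi\gamma.$$
Since $c_V=0$,
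$$x\mu=0,\qquad q\mu=b_{N-2}+b_{N-1}\pi'q'\gamma,\qquad p\mu=b_{N-1}.$$
Thus $M_0=\Lambda\mu U'$ is a copy of $R\otimes U'$ containing $b_{N-2}U'$ and $b_{N-1}U'$, and
$$G_1=V\oplus a_{N-1}U\oplus\beta U'\oplus M_0.$$
We have $x\beta U'\subseteq M_0$ and $y\beta=\iota'+y_V\gamma$. So $G_1/M_0$ is the module $X$ of the new datum. Apply Lemma 2 with $\alpha=a_0$ and with $\beta^*$ zero on the first three summands. ∎

## 5. Every module has a shadow

A **frame** on $M$ is a filtration $M_0\subseteq M_1\subseteq M$ with $M_0=R\otimes U'$ and $M/M_1=R\otimes U$ that satisfies the following conditions. Here $L=M_1+JM$ and $Z=\operatorname{soc}M_0$.

- **(F1)** $x^2L+y^2L\subseteq Z$.
- **(F2)** There is $\sigma:M\to U$ killing $yM_1+Z$, with $\sigma x^2$ surjective.
- **(F3)** There is $\beta:U'\to L$ such that $x\beta U'\subseteq M_0$, the map $y^2\beta$ is injective, and $x^2\beta=y^2\beta\nu$ for a nilpotent $\nu$.

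**Lemma 4.** *A framed module is isomorphic to $G(V)$ for a good datum $V$. If $cM_1\subseteq M_0$, the datum is reduced.*

*Proof.* Choose $\alpha,\beta^*$ as in (E1) and (E2). By (F1), we may normalize so that $\sigma x^2\alpha=1$ and $\beta^*y^2\beta=1$.

On $M_0$, the map $\sigma$ kills $yM_0+Z=\ker(xy)$. Subtracting a map of the form $\gamma xy$, we may assume $\sigma M_0=0$. This changes neither $\sigma y$ nor $\sigma x^2$.

Similarly, the image of $\beta$ in $R\otimes U$ lies in the radical and is killed by $x$, so it lies in $xyR\otimes U$. Subtracting a map of the form $xy\gamma$, we may assume $\beta U'\subseteq M_1$. This changes neither $x\beta$ nor $y^2\beta$.

The module $X=M_1/M_0$ is killed by $x^2,y^2$. Consider the induced maps into and out of $X$:
$$\iota_0=x\alpha,\quad s=x\iota_0,\quad t=\beta,\qquad s^*=\sigma,\quad \pi_0=\beta^*y,\quad t^*=\pi_0y.$$
They satisfy
$$xs=ys=xt=0,\qquad s^*y=t^*x=t^*y=0,$$
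$$s^*s=1,\qquad t^*t=1,\qquad t^*\iota_0=0,\qquad \pi_0s=0.$$
Replace $t$ by $t-ss^*t$, so that also $s^*t=0$.

Put $V=\ker s^*\cap\ker t^*$, with the module structure of $\ker t^*/sU$, and define
$$\iota=\iota_0-ss^*\iota_0,\qquad \pi=s^*x|_V,\qquad \iota'=yt,\qquad \pi'=\pi_0|_V.$$
The identities above show that this is a datum with $X=X(V)$. In particular, $\pi c=s^*y^2=0$ and $c\iota'=x^2t=0$. It is good because
$$\delta'=\pi_0q'yt=\beta^*x^2\beta=\nu.$$
Finally,
$$\iota_0-\iota=x(\iota_0s^*\iota_0),\qquad \pi_0-\pi'\mathrm{pr}=(\pi_0t\,\pi_0)y.$$
So Lemma 2 applies. The last assertion holds because $V$ is a subquotient of $X$. ∎

**Lemma 5.** *Every module $M$ with $\zeta M=0$ has a frame.*

*Proof.* The maps $x^2,y^2:M/JM\to\operatorname{soc}M$ form a Kronecker module. Decompose it as $(T'\rightrightarrows S')\oplus(T''\rightrightarrows S'')$, where the first part collects the indecomposable summands on which $x^2$ is injective.

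By Kronecker's classification, each remaining summand is preinjective, or is regular with $y^2$ invertible and $x^2(y^2)^{-1}$ nilpotent. Thus $y^2:T''\to S''$ has a right inverse whose composite $\nu$ with $x^2$ is nilpotent.

Put $U=T'$ and $U'=S''$. Let $\alpha:U\to M$ lift the inclusion of $T'$, and let $\beta:U'\to M$ lift that right inverse. Choose $\sigma:M\to U$ with $\sigma S''=0$ and $\sigma x^2\alpha=1$. Then $\sigma x^2$ is the projection onto $T'$, and
$$\sigma y^2=d\sigma x^2\quad(d=\sigma y^2\alpha),\qquad x^2\beta=y^2\beta\nu.$$
Put $\lambda=\sigma y-d\sigma c$ and $\mu=x\beta-c\beta\nu$. By (1) and (2),
$$\lambda y=0,\quad \lambda p=\sigma x^2,\quad \lambda q'=\sigma c,$$
$$x\mu=0,\quad p\mu=y^2\beta,\quad q\mu=c\beta.$$
So $\lambda$ defines a surjection $j:M\to R\otimes U$, and $\mu$ defines an injection $R\otimes U'\to M$.

The map $j\mu$ has image in the radical and is killed by $x$. Hence $j\mu=jxy\gamma$ for some $\gamma:U'\to M$. Replace $\beta$ by $\beta-y\gamma$. This preserves $x^2\beta$ and $y^2\beta$, and it replaces $\mu$ by $\mu-xy\gamma+x^2\gamma\nu$. Now $j\mu=0$.

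Take $M_0=\Lambda\mu U'$ and $M_1=\ker j$. Then $Z=S''$ and $L$ is the preimage of $T''$, which gives (F1). The identities $\sigma y=\lambda+d\lambda q'$ and $x\beta=\mu+q\mu\nu$ give (F2) and (F3). ∎

The next lemma is the exchange step. It removes all occurrences of the path $c$, at the cost of a free summand.

**Lemma 6.** *Let $V$ be a good datum and put $C=c_VV$. There is a good reduced datum $V^+$ with*
$$G(V)\oplus(\Lambda\otimes C)\cong G(V^+).$$

*Proof.* Choose $\rho:C\to V$ such that $c_V\rho$ is the inclusion, and choose a projection $\rho^*:V\to C$. Then
$$\rho^*c_V\rho=1,\qquad c_V\rho\rho^*c_V=c_V.$$
Keeping these identities, we may arrange that
$$\rho^*(yx)_V^{\,j}\rho=0\quad(1\le j\le m-2),\qquad \pi\rho=0,\qquad \rho^*\iota'=0.\tag{7}$$
For the first condition, add $\sum_{i=1}^{m-2}(yx)_V^i\rho u_i$ to $\rho$. The equations for the $u_i\in\operatorname{End}C$ are unitriangular. For the other two, replace $\rho$ by $\rho-\iota\pi\rho$ and $\rho^*$ by $\rho^*-\rho^*\iota'\pi'$. This does not change $x_V\rho$ or $\rho^*y_V$.

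Let $M=G(V)\oplus(\Lambda\otimes C)$. For a basis element $g$ of $\Lambda$, let $[g]:M\to C$ be its coefficient in the second summand. Put
$$\lambda_1=\rho^*y_V\mathrm{pr}-[p],\qquad \mu_1=x_V\rho+xy\otimes1,$$
$$\lambda=(a_{N-2}^*,\lambda_1):M\to U\oplus C,\qquad \mu=(b_1,\mu_1):U'\oplus C\to M.$$
From (4) and (5),
$$\lambda y=0,\quad x\mu=0,\quad \lambda p=(a_0^*,-[1]),\quad p\mu=(b_{N-1},\zeta\otimes1).$$
Also $\lambda\Lambda\mu=0$. The only terms needing a check are
$$\lambda_1(xy)^{j-1}\mu_1=\rho^*(yx)_V^{\,j}\rho-[p]\big((xy)^j\otimes1\big),\qquad 1\le j\le m.$$
Both summands are $1$ for $j=m-1$, and both vanish otherwise.

Let $M_0$ be the image of the injection defined by $\mu$, and let $M_1$ be the kernel of the surjection defined by $\lambda$. Then $M_0\subseteq M_1\subseteq G_1\oplus(J\otimes C)$, and
$$L=\ker(a_0^*|_{G(V)})\oplus(J\otimes C),\qquad Z=b_{N-1}U'\oplus(\zeta\otimes C).$$
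So (F1) follows from (4).

For (F2), take $\sigma=(a_{N-1}^*,\ \rho^*\mathrm{pr}-[cy])$. It kills $Z$, and $\sigma x^2=(a_0^*,-[1])$. By (5) and (7),
$$\sigma y=(a_{N-2}^*+\delta a_1^*,\ \lambda_1+\rho^*p_V\iota a_1^*),$$
which vanishes on $M_1$.

For (F3), take $\beta=(b_0,\ \rho+y\otimes1)$. Then
$$x\beta=(b_1+b_{N-2}\delta',\ \mu_1+b_{N-2}\pi'p\rho),\qquad y^2\beta=p\mu,$$
and $x^2\beta=y^2\beta\nu$ for the nilpotent map
$$\nu=\begin{pmatrix}\delta'&\pi'p\rho\\0&0\end{pmatrix}.$$

It remains to show that $cM_1\subseteq M_0$. Let $z\in M_1$ and put $v=\mathrm{pr}\,z$. The equation $\lambda_1q'z=0$ says that $[y]z=\rho^*c_Vv$. Modulo $G_0+\zeta\otimes C\subseteq M_0$, we therefore have
$$cz\equiv c_Vv+cy\otimes\rho^*c_Vv=(c_V\rho+cy\otimes1)\rho^*c_Vv\equiv q\mu_1\rho^*c_Vv.$$
The last element lies in $M_0$. Now apply Lemma 4. ∎

By Lemmas 4–6, every module is stably isomorphic to $G(V)$ for a good reduced datum $V$.

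## 6. The shadow is unique

For a shadow $V$, write $H(V)=H_x\oplus H_y$.

**Proposition 7.** *Let $V,\tilde V$ be good reduced data. Every homomorphism $\varphi:G(V)\to G(\tilde V)$ determines a morphism of shadows $F(\varphi):V\to\tilde V$. The induced maps $H(\varphi):H(V)\to H(\tilde V)$ form an additive functor, which kills all maps factoring through a projective module.*

*Proof.* We mark the structure maps of $\tilde V$ with a tilde.

**Step 1: invariant subspaces.** Put $\kappa=\tilde a_0^*\varphi b_0$. By (4),
$$\kappa=\tilde a_{N-1}^*\varphi x^2b_0=\tilde a_{N-1}^*y^2\varphi b_0\delta'=\tilde\delta\kappa\delta'.$$
Since $\delta'$ is nilpotent, $\kappa=0$. Applying (4) to $\varphi b_{N-1}=y^2\varphi b_0$, we see that $\varphi$ maps $Z=b_{N-1}U'$ into $\tilde Z$. It therefore also respects
$$L=\ker a_0^*=\{z:x^2z\in Z\}$$
and
$$W=x^2G(V)+cL+Z=a_{N-1}U\oplus b_{N-2}U'\oplus Z.$$
Since $\tilde a_1^*=\tilde a_{N-1}^*c$ and $\tilde b_0^*=\tilde b_{N-1}^*y^2-\tilde\theta\tilde a_1^*$, we obtain
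$$cz\in Z\ \text{ and }\ y^2z=0\quad\Longrightarrow\quad \tilde a_1^*\varphi z=0=\tilde b_0^*\varphi z.\tag{8}$$

In particular, the coordinates $\tilde a_0^*,\tilde a_1^*,\tilde b_0^*$ vanish on $\varphi V$. Also $xv-x_Vv$ and $yv-y_Vv$ lie in $W$ for $v\in V$. By (5), it follows that
$$f=f_\varphi=\mathrm{pr}\,\varphi|_V$$
is a module map $V\to\tilde V$.

**Step 2: correcting $f$.** Put
$$\omega=\tilde a_{N-1}^*\varphi b_{N-2}=\tilde a_1^*\varphi b_0,\qquad A_\varphi=\tilde a_{N-1}^*\varphi a_{N-1},\qquad B_\varphi=\tilde b_0^*\varphi b_0.$$
Apply (5) to the equations $\varphi x=x\varphi$ on $a_0U$ and $V$, and $\varphi y=y\varphi$ on $b_0U'$ and $V$. On homology this gives
$$\begin{aligned}H_x:&\quad f\iota=\tilde\iota(\tilde a_0^*\varphi a_0),&\tilde\pi f&=A_\varphi\pi+\omega\pi'p,\\ H_y:&\quad f\iota'=\tilde\iota'B_\varphi+p_{\tilde V}\tilde\iota\omega,&\tilde\pi'f&=(\tilde b_{N-1}^*\varphi b_{N-1})\pi'.\end{aligned}\tag{9}$$

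Let $\Phi$ be the composite $V\to R\otimes\tilde U\to\tilde V$ of the homomorphisms defined by $\omega\pi'$ and $\tilde\iota$. With the words evaluated in $\tilde V$ and $V$,
$$\Phi=\sum_i p_i\tilde\iota\omega\pi'\bar p_i.$$
On $H_x$, the odd terms vanish and the even terms with $i>0$ land in $\operatorname{im}x$. So $\Phi$ induces $\tilde\iota\omega\pi'p$ there. On $H_y$, only the term $i=N-2$ survives, and $\Phi$ induces $p_{\tilde V}\tilde\iota\omega\pi'$.

By (9), $F(\varphi)=f-\Phi$ preserves the image and kernel of each idempotent. It is therefore a morphism of shadows. Its four components on homology are:

- the map induced by $f$ on $H_x/\operatorname{im}\varepsilon$;
- $A_\varphi$ on $H_x/\ker\varepsilon\cong U$;
- the map induced by $f$ on $\ker\varepsilon'$;
- $B_\varphi$ on $\operatorname{im}\varepsilon'\cong U'$.

**Step 3: functoriality.** Clearly $F$ is linear and $F(1)=1$. Let $\psi:G(\tilde V)\to G(\hat V)$ be another homomorphism.

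By Step 1, homomorphisms respect $Z$ and $W\cap\ker x=a_{N-1}U\oplus Z$. Hence $A_{\psi\varphi}=A_\psi A_\varphi$. They also respect $L$ and $V+JG(V)=\ker a_0^*\cap\ker b_0^*$. Hence $B_{\psi\varphi}=B_\psi B_\varphi$.

It remains to compare $f_{\psi\varphi}$ with $f_\psi f_\varphi$ on homology. For $v\in V$, their difference is $\mathrm{pr}\,\psi z$, where
$$z=\varphi v-f_\varphi v\in E:=\bigoplus_{i\ge2}\tilde a_i\tilde U\oplus\bigoplus_{i\ge1}\tilde b_i\tilde U'.$$

Suppose $x_Vv=0$. Then $yx$ kills $v$ and $f_\varphi v$, and hence $z$. The table gives
$$E\cap\ker(yx)\subseteq x\tilde L+\tilde W.$$
By Step 1 and (5), $\mathrm{pr}\,\psi z\in x_{\hat V}\hat V$.

Suppose $y_Vv=0$. Then $yz\in\tilde Z\cap yE=0$. The table gives
$$E\cap\ker y=y(E\cap\ker x)+\tilde Z.$$
Both $c$ and $y^2$ kill $E\cap\ker x$. By (8) and (5), $\mathrm{pr}\,\psi z\in y_{\hat V}\hat V$.

Thus $H$ is a functor.

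**Step 4: projectives.** Take $V=R$ and $U=U'=k$. Let $\iota,\pi$ be the inclusion and coefficient of $r_0$, and let $\iota',\pi'$ be those of $r_{N-2}$. This datum is good and reduced, with $\varepsilon=\varepsilon'=1$ and $\theta=1$.

Since $\zeta a_0=b_{N-1}\ne0$, the submodule $\Lambda a_0$ is free, and hence a summand. Let $e$ be a projection onto it. Then $ea_{N-1}\in\operatorname{soc}\Lambda a_0=kb_{N-1}$, and $b_0^*$ kills $\Lambda a_0$. So $A_e=B_e=0$, and $H(e)=0$. Every map factoring through a projective is a sum of maps factoring through $e$. ∎

**Proof of Theorem A.** By Propositions 1 and 3, $G$ defines an additive map from isomorphism classes of admissible shadows to stable isomorphism classes of $\Lambda$-modules. It is surjective by Section 5.

For injectivity, let $\varphi:G(V)\to G(\tilde V)$ and $\psi$ be mutually inverse in the stable category. By Proposition 7, $F(\varphi)$ and $F(\psi)$ induce mutually inverse maps on $H$. Fitting's lemma for their two composites gives decompositions of shadows
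$$V=V_1\oplus V_0,\qquad \tilde V=\tilde V_1\oplus\tilde V_0,$$
where $F(\varphi)$ maps $V_1$ isomorphically onto $\tilde V_1$, and the composites are nilpotent on $V_0$ and $\tilde V_0$. These composites induce the identity on homology, so $H(V_0)=H(\tilde V_0)=0$.

All four summands are admissible by Proposition 1, and $G(V_0)=V_0$ and $G(\tilde V_0)=\tilde V_0$. Neither of these two modules has a projective summand. Krull–Schmidt cancellation gives $V_0\cong\tilde V_0$, and hence $V\cong\tilde V$.

So $G$ is an isomorphism of monoids, and it matches their indecomposable elements. Proposition 1 lists the indecomposable admissible shadows. Finally, $\zeta$ acts on $G(V)$ as $b_{N-1}\theta a_0^*$, so $\Lambda a_0U_1$ is a maximal free summand, of rank equal to $\operatorname{rank}\theta$. This gives the stated modules and their dimensions. ∎

## 7. Several simple modules

Let $I$ be a finite set with permutations $\xi,\eta$ satisfying $\xi^3=\eta^3=1$. Let $m:I\to\mathbb Z_{\ge2}$ be constant on the orbits of $\xi\eta$, with $(\xi\eta)^{m(i)}i=i$.

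Form the quiver with arrows $i\to\xi i$ and $i\to\eta i$. Let $x$ and $y$ be the sums of the arrows of the two kinds. Put
$$p=\sum_i(xy)^{m(i)-1}e_i,$$
define $c,q,q'$ by (1), and impose the relations (2). The result $\Lambda_I$ is a symmetric algebra: a weighted surface algebra [ES] whose triangles are coloured alternately $x$ and $y$.

A band for $\Lambda_I$ is a periodic walk in this quiver, with starred letters staying at their vertex. As before, the alphabets alternate and the paths of $c^{\pm1}$ are forbidden. The exceptional bands are those of the form $\cdots q'y^*q'y^*\cdots$.

**Theorem B.** *The classification of Theorem A holds for $\Lambda_I$, with $G(V)$ and $M(w,P)$ formed in $I$-graded vector spaces. The same pairs $(w,P)$ classify the non-projective indecomposable modules of every iterated silting mutation of $\Lambda_I$.*

*Proof.* Carry out Sections 2–6 in $I$-graded vector spaces. Read $\Lambda\otimes U$ as $\bigoplus_i\Lambda_Ie_i\otimes U_i$, and similarly for $R\otimes U$. Read $m$ and $N=2m$ separately on each alternating cycle. In particular, each chain $(a_i)$ or $(b_i)$ has the length belonging to the cycle along which it runs.

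Graded vector spaces form a semisimple category, so all lifts, complements and extensions can be chosen compatibly with the vertices. The computations use only (1), (2) and the description of $R$, which hold at each vertex. Four steps use more than this.

1. In Proposition 1, take one copy of the five vertices for each $i\in I$. Let $d_x$ and $d_y$ go from copy $i$ to copies $\xi i$ and $\eta i$, and let the long zero relations be the paths of $c$. The algebra is still clannish.
2. The duality of Section 4 replaces $(\xi,\eta)$ by $(\eta^{-1},\xi^{-1})$. It therefore preserves the class of algebras considered.
3. In Lemma 5, the Kronecker quiver becomes a union of alternately oriented quivers of type $\tilde A$. An indecomposable on which $x^2$ is not injective is a string beginning at a source that lacks its $x^2$-arrow. Send each sink of this string to the preceding source. This is a right inverse of $y^2$ whose composite with $x^2$ is nilpotent.
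4. In Step 4 of Proposition 7, use each indecomposable summand of $R$. This produces every indecomposable projective.

Finally, as in [EJS, §2], a silting mutation of a symmetric algebra is a derived equivalent symmetric algebra. Derived equivalent self-injective algebras are stably equivalent [Rk], which transports the classification. ∎

**Corollary.** *Theorems A and B classify the indecomposable modules of every 2-block with generalized quaternion defect group and one or three simple modules. This includes every block with defect group $Q_8$.*

*Proof.* Let the defect group have order $2^n$. A block with one simple module is Morita equivalent to $kQ_{2^n}$. A block with three is derived equivalent to Erdmann's algebra $Q(3\mathcal K)^{2,2,2^{n-2}}$ [E, H]. This is $\Lambda_I$ for $I=\mathbb Z/3$, $\xi i=i+1$, $\eta=\xi^{-1}$ and $m=(2,2,2^{n-2})$, so [Rk] applies. Two simple modules occur only for $n\ge4$ [E]. ∎

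Blocks with two simple modules are not covered by this paper.
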